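# The Benjamin–Feir–Newell line is the threshold for global well-posedness of the complex Ginzburg–Landau equation on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_tu=a\Delta_Au-b|u|^{2\sigma}u$ on a closed surface, with $\operatorname{Re}a,\operatorname{Re}b>0$, with or without space-time white noise. We prove that it defines a global flow for every degree $\sigma$ if and only if $\operatorname{Re}(a\bar b)\ge0$. On this side of the threshold, the stochastic equation comes down from infinity however strong the dispersion is. On the other side, we construct self-similar singularities for all large $\sigma$ and locate the critical degree up to a logarithm. These singularities persist under the noise for suitable data, and they force heavy tails for the solution from every fixed initial datum.

## 1. Introduction

Let $M$ be a closed, connected, orientable Riemannian surface, let $A$ be a smooth real 1-form, and put $\Delta_A=-(d-iA)^*(d-iA)$. Let $\sigma\ge1$ be an integer and $f(u)=|u|^{2\sigma}u$. For $\operatorname{Re}a>0$, $\operatorname{Re}b>0$ and $\gamma>0$, consider

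$$\partial_tu=a\Delta_Au-bf(u),\tag{CGL}$$

$$\partial_tu=a\Delta_Au-b:\!f(u)\!:+\sqrt{2\gamma}\,\xi .\tag{SCGL}$$

Here $\xi$ is complex space-time white noise. Equation (SCGL) is the Wick-renormalized equation of Robert and Zine [RZ], whose $m$ is $\sigma+1$. Its data lie in $\mathcal C^{s_0}(M)$, for a fixed $s_0\in(-\frac2{2\sigma+1},0)$. Set

$$\theta=\arg a,\qquad c=-\frac{\operatorname{Re}(a\bar b)}{|a||b|}.$$

The curve $c=0$ is the Benjamin–Feir–Newell line of pattern formation theory. Both terms on the right of (CGL) dissipate the $L^2$ norm. The basic question is whether this prevents singularities.

### Previous results

*Global existence for (CGL).* On flat domains, the classical $L^p$ and $H^1$ estimates [DGL, GV] give global solutions when

$$\sigma(1-\cos\theta)<1\qquad\text{or}\qquad c<\frac{\sqrt{2\sigma+1}}{\sigma+1}.\tag{G}$$

*Singularities.* The possibility of singularities and intermittent bursts has been studied since [BCDGG, DGL], partly as a model for Navier–Stokes. Plecháč and Šverák [PS] found self-similar singularities numerically. Rottschäfer [R] constructed cubic profiles in dimensions $2<d<4$ near the Schrödinger limit. Dahne and Figueras [DF] gave computer-assisted constructions with $\operatorname{Re}b=0$, for $(d,\sigma)=(1,2.3)$ and $(3,1)$; see also [DS]. The blow-up results [MZ, CDW] concern nonlinear gain, $\operatorname{Re}b<0$. We know of no previous blow-up theorem in dimension two with $\operatorname{Re}a,\operatorname{Re}b>0$.

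*Global existence for (SCGL).* Robert and Zine, following Trenberth's work on the torus [T], prove global well-posedness under a weak-dispersion condition. In our notation it reads $(2\sigma+1)(1-\cos\theta)<2$. On the torus, Matsuda [M] treats the cubic equation without this restriction, and [T] treats almost every datum for the Gibbs measure when $a/b$ is real. See [CCL] for ergodicity.

### New results

**Theorem 1 (self-similar singularities).** *For each $\theta\in(-\frac\pi2,\frac\pi2)$ there is $C_\theta$ with the following property. If*

$$c>0\qquad\text{and}\qquad\sigma\ge C_\theta\,c^{-2}\log(2/c),\tag{B}$$

*then $\partial_tU=a\Delta U-bf(U)$ has a smooth solution on $(-\infty,0)\times\mathbb R^2$ of the form*

$$U(t,y)=(-t)^{-\Gamma/(2\sigma)}\,Q\Big(\frac{|y|^2}{-4t}\Big),\qquad\operatorname{Re}\Gamma=1,\quad Q(0)>0,$$

*which satisfies*

$$|\nabla^jU(t,y)|\le C\,(|t|^{1/2}+|y|)^{-1/\sigma-j},\qquad j=0,1,2.\tag{1.1}$$

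Let $\Psi$ be the stochastic convolution of [RZ], and fix $0<t_1<t_2$. For the solution $u$ of (SCGL) with datum $u_0$, put

$$X(u_0)=\sup_{t_1\le t\le t_2}\|u(t)-\Psi(t)\|_\infty,$$

with $X(u_0)=\infty$ if $u$ does not live beyond $t_2$.

**Theorem 2 (blow-up and heavy tails).** *Assume (B), and let $x_0\in M$.*

1. *Some smooth solution of (CGL) blows up at a finite time $T$, with $(T-t)^{1/(2\sigma)}|u(t,x_0)|\to Q(0)$.*
2. *Almost surely, for every sufficiently small $T>0$ there is a datum $u_0\in\mathcal C^{s_0}$ whose solution of (SCGL) blows up at time $T$, with $(T-t)^{1/(2\sigma)}|(u-\Psi)(t,x_0)|\to Q(0)$.*
3. *For every deterministic $u_0\in\mathcal C^{s_0}$ there is $\nu<\infty$ such that $\mathbb P(X(u_0)\ge\Lambda)\ge\Lambda^{-\nu}$ for all large $\Lambda$.*

**Theorem 3 (global flow).** *Assume (G). Then (CGL) is globally well-posed on $M$. Almost surely, (SCGL) is globally well-posed for all $u_0\in\mathcal C^{s_0}$ simultaneously, and*

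$$\mathbb P\Big(\sup_{u_0}X(u_0)\ge\Lambda\Big)\le C\exp\big(-\Lambda^{1/(2\sigma+1)}/C\big).$$

Condition (G) contains the range of [RZ], every cubic equation, and every degree when $c\le0$. The last case includes the Gibbsian equations, $a/b>0$, at arbitrary dispersion. Theorems 2 and 3 immediately give the threshold.

**Corollary.** *For any $M$, $A$, $\gamma$ and any fixed $u_0$, the following are equivalent.*

- *$\operatorname{Re}(a\bar b)\ge0$.*
- *For every $\sigma$, all smooth solutions of (CGL) are global.*
- *For every $\sigma$, almost surely all solutions of (SCGL) are global.*
- *For every $\sigma$, $X(u_0)$ has finite moments of all orders.*

For $c>0$, condition (G) holds whenever $\sigma\le c^{-2}$. So the least degree $\sigma_*$ at which blow-up occurs satisfies

$$c^{-2}<\sigma_*\le C_\theta\,c^{-2}\log(2/c)+1.$$

Thus, for fixed $\theta$ and $c\downarrow0$, the classical range of global existence is optimal up to a logarithm.

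We do not decide the degrees between (G) and (B). The datum in Theorem 2(2) depends on the noise, and we do not claim that a fixed datum explodes with positive probability. Our result for fixed data is Theorem 2(3).

### Sources of the methods

The core of our profile is a solution of Liouville's equation, as in the planar Lane–Emden problem with large exponent [AG]. The new mechanism is a slow drift of the decay exponent of this core, which occurs because $b/a$ is not real. A different large-power limit was used for the defocusing Schrödinger equation in dimension twelve in [O].

Section 4 is a Lyapunov–Perron construction, as is usual for blow-up of finite codimension. Section 6 localizes the estimates of [DGL, GV] and uses the doubling argument of Poláčik, Quittner and Souplet [PQS]. Chevyrev and Gubinelli [CG] developed the use of rescaling to remove the noise from a priori estimates for singular SPDEs.

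## 2. Proof of Theorem 1

Rescaling $y$ and $U$, we may assume $|a|=|b|=1$. Write $a_1=\cos\theta$ and $k=-b/a=c+id$. Since $\frac\pi2<|\arg b-\theta|<\frac\pi2+|\theta|$, we have

$$c^2+d^2=1,\qquad|d|\ge a_1.$$

Put

$$\varepsilon=\frac1{2\sigma},\qquad\eta=\frac1{\sigma c^2},\qquad x_1=c\eta .$$

Condition (B) says that $\eta\log(2/c)\le\eta_0:=1/C_\theta$. We take $\eta_0$ small, depending only on $a_1$. In Steps 1–4 all constants depend only on $a_1$.

The profile equation is

$$a(xQ')'-xQ'-\varepsilon\Gamma Q=b|Q|^{2\sigma}Q.\tag{2.1}$$

In terms of $P=-xQ'/(\varepsilon Q)$ and $N=x|Q|^{2\sigma}/\varepsilon$, it becomes

$$xP'=kN+\varepsilon P^2+\bar a\,x(P-\Gamma),\qquad xN'=(1-\operatorname{Re}P)N.\tag{2.2}$$

We seek a solution with $P(0)=0$ and $P(\infty)=\Gamma$. The first term in (2.2) will carry $\operatorname{Re}P$ from $0$ to $2$. The second will bring it slowly to $1$. The third will then hold $P$ near $\Gamma$.

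We use two real shooting parameters $(h,\omega)$, and set $\Gamma=1+i\omega/c$ and $L=h/\eta$. Define $Jz=(\operatorname{Re}z,\,c\operatorname{Im}z)$ and

$$\tau=L+\log(x/x_1),\qquad Y=JP,\qquad n=cN,\qquad W=cP=cY_1+iY_2.$$

Then (2.2) reads

$$\dot Y=n\,(1,d)+\eta\,J(W^2/2)+\eta\,e^{\tau-L}J\big(\bar a(W-c\Gamma)\big),\qquad\dot n=(1-Y_1)n.\tag{2.3}$$

For bounded $\omega$ and $\tau\le L$, all coefficients are bounded uniformly in $c$.

**Step 1: the slow flow.** The solution of $dY/ds=J(W^2/2)$ starting at $(2,2d)$ has $W=2/(c(1-s)-id)$. That is,

$$Y^0(s)=\frac{2\,(1-s,\ d)}{c^2(1-s)^2+d^2},\qquad0\le s\le1.$$

In particular $|Y_2^0|\le2/a_1$. With $w=1-s$,

$$Y_1^0-1=\frac{2w-c^2w^2-d^2}{c^2w^2+d^2}.$$

The denominator lies in $[d^2,1]$. The numerator has $w$-derivative in $[2d^2,2]$, equals $-d^2$ at $w=0$, and equals $3c^2/4$ at $w=\frac12$. Hence there is $s_*\in[\frac12,1-\frac{d^2}2]$ such that

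$$2a_1^2\le\frac{Y_1^0(s)-1}{s_*-s}\le\frac2{a_1^2}\qquad(s\ne s_*).$$

Let $\delta=a_1^2/4$ and $\mu=a_1^4/16$. Then

$$\pm\big(Y_1^0(s_*\mp\delta)-1\big)\ge8\mu,\qquad\int_0^s(Y_1^0-1)\ge2\mu s\quad(0\le s\le s_*+\delta).\tag{2.4}$$

Indeed, the integral is at least $a_1^2s/2$ for $s\le s_*$. For $s_*\le s\le s_*+\delta$ it is at least $a_1^2/4-\delta^2/a_1^2=3a_1^2/16$.

From now on $(h,\omega)$ ranges over the rectangle

$$|h-s_*|\le\delta,\qquad|\omega|\le2/a_1+1.$$

On it, $\frac14\le h\le1$.

**Step 2: the inner solution.** We claim that, for small $\eta$, (2.3) has a solution on $(-\infty,L]$ with the following properties. It depends continuously on $(h,\omega)$. As $\tau\to-\infty$, it satisfies $Y=O(e^\tau)$ and $n\sim2e^\tau$. Finally,

$$|Y(L)-Y^0(h)|\le\mu,\qquad0<n(L)\le Ce^{-\mu/(4\eta)}.\tag{2.5}$$

Substitute $n=2\exp(\tau-\int_{-\infty}^\tau Y_1)$ and integrate the equation for $Y$ from $-\infty$. Use the norm $\sup_{\tau\le-\tau_0}e^{-\tau}|Y(\tau)|$. On the ball of radius $5$, the resulting map is bounded by $2\sqrt2\exp(5e^{-\tau_0})+C\eta$ and has Lipschitz constant $Ce^{-\tau_0}$. It is therefore a contraction of that ball for a fixed large $\tau_0$.

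If the two terms with coefficient $\eta$ are deleted, the solution is the Liouville bubble

$$Y=\frac{2e^\tau}{1+e^\tau}(1,d),\qquad n=\frac{2e^\tau}{(1+e^\tau)^2}.$$

Fix $\tau_1>0$. By the contraction estimate and Gronwall's lemma, for small $\eta$ our solution extends to $\tau_1$ and is within $C_{\tau_1}\eta$ of the bubble. So, for $\eta$ small depending on $\tau_1$,

$$|Y(\tau_1)-Y^0(0)|+n(\tau_1)\le6e^{-\tau_1}.$$

For $\tau_1\le\tau\le L$ let $D(\tau)=|Y(\tau)-Y^0(\eta(\tau-\tau_1))|$. As long as $D\le\mu$, the integral bound in (2.4) gives

$$n(\tau)\le n(\tau_1)e^{-\mu(\tau-\tau_1)}.$$

Then (2.3) gives

$$D(\tau)\le Ce^{-\tau_1}+C\eta+C\eta\int_{\tau_1}^\tau D,$$

with $C$ independent of $\tau_1$. Since $\eta L\le1$, Gronwall's lemma yields $D\le C(e^{-\tau_1}+\eta)$. Choose $\tau_1$ large and then $\eta$ small, so that this is at most $\mu/2$. By continuity, the solution and these bounds extend to $L$. Since $|Y^0(h-\eta\tau_1)-Y^0(h)|\le C\eta\tau_1\le\mu/2$ for small $\eta$, (2.5) follows.

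**Step 3: the outer solution.** Let $N_1=n(L)/c$ and $\ell=\log(1+1/x_1)$. We have $c^{-1}\le e^{\eta_0/\eta}$. So, for small $\eta_0$,

$$N_1e^\ell\le Cc^{-2}\eta^{-1}e^{-\mu/(4\eta)}\le\eta^2.$$

Also $\eta\ell\le\eta_0+\eta\log(1/\eta)$, which is as small as we wish.

For continuous $r:[x_1,\infty)\to\mathbb C$ with $\|r\|:=\sup(1+x)|r(x)|\le1$, put

$$N[r](x)=N_1\exp\Big(-\int_{x_1}^x\operatorname{Re}r(y)\,\frac{dy}y\Big).$$

Since $\int_{x_1}^\infty\frac{dy}{y(1+y)}=\ell$, we have $N[r]\le\eta^2$ and $|N[r]-N[\tilde r]|\le\eta^2\ell\|r-\tilde r\|$. The pair $(\Gamma+r,N[r])$ solves (2.2) provided that

$$r(x)=-\int_x^\infty e^{-\bar a(y-x)}\Big[\varepsilon(\Gamma+r(y))^2+kN[r](y)\Big]\frac{dy}y.$$

The bracket is bounded by $C\eta$ and is $C\eta$-Lipschitz in $r$. Moreover,

$$(1+x)\int_x^\infty e^{-a_1(y-x)}\frac{dy}y\le C\ell\qquad(x\ge x_1).$$

The contraction principle gives a solution, continuous in $(h,\omega)$, with $\|r\|\le C\eta\ell\le\mu$.

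**Step 4: matching.** The two values of $N$ at $x_1$ agree by construction. The two values of $P$ agree exactly when the continuous map

$$(h,\omega)\longmapsto Y(L)-(1,\omega)-Jr(x_1)$$

vanishes. This map is within $2\mu$ of $Y^0(h)-(1,\omega)$. By (2.4), its first component has opposite signs on the sides $h=s_*\pm\delta$. Its second component has opposite signs on the sides $\omega=\pm(2/a_1+1)$. The Poincaré–Miranda theorem gives a zero.

**Step 5: the profile.** Constants may now depend on all parameters. We have a solution of (2.2) on $(0,\infty)$. At $0$, $P=O(x)$ and $N/x$ has a positive limit. At infinity, $P=\Gamma+O(1/x)$ and $N$ is bounded. Hence $|P|+|xP'|\le C\min(x,1)$. Define

$$Q(x)=Q(0)\exp\Big(-\varepsilon\int_0^xP(y)\,\frac{dy}y\Big),\qquad Q(0)=\Big(\varepsilon\lim_{x\to0}N/x\Big)^{\varepsilon}.$$

Then $N=x|Q|^{2\sigma}/\varepsilon$, so $Q$ solves (2.1) and $|Q|\le C(1+x)^{-\varepsilon}$. For $j=1,2$ and $y\ne0$, the bounds on $P$ give

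$$|\nabla^jU|\le C|y|^{-j}\min(|y|^2/|t|,1)\,|U|,$$

which proves (1.1). In particular $U(-1,\cdot)\in W^{2,\infty}$, so it solves the elliptic profile equation across the origin. It is smooth by elliptic regularity. ∎

## 3. Local theory at a given scale

Put $\alpha=1/\sigma$ and $S(t)=e^{ta\Delta_A}$. Fix $\kappa>0$ small and $q<\infty$ large, as required in [RZ], with

$$3\kappa+2/q\le\alpha/2.$$

As in [RZ], $\mathcal C^s$ is the completion of $C^\infty(M)$ in the Hölder–Besov norm. It is separable, and $S$ is strongly continuous on it.

A solution of (SCGL) is $u=\Psi+v$, where $v$ is a mild solution of

$$\partial_tv=a\Delta_Av-bf(v)+R(t,v),\qquad R(t,v)=\sum_{\substack{j\le\sigma+1,\ l\le\sigma\\ j+l\le2\sigma}}Z_{jl}(t)\,v^j\bar v^l,\tag{3.1}$$

and $Z_{jl}=-b\binom{\sigma+1}j\binom\sigma l:\!\Psi^{\sigma+1-j}\bar\Psi^{\sigma-l}\!:$. The case $Z=0$ is (CGL). Write

$$z(t)=\sum\|Z_{jl}(t)\|_{\mathcal C^{-\kappa}},\qquad\mathcal Z_I=\|z\|_{L^q(I)}.$$

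We use two results of [RZ].

**(F1)** [RZ, Proposition 3.4]. Almost surely $\Psi\in C(\mathbb R_+;\mathcal C^{-\kappa})$. For each bounded interval $I$,
$$\mathbb P(\mathcal Z_I>K)\le C_I\exp(-K^{2/(2\sigma+1)}/C_I).$$

**(F2)** [RZ, Proposition 4.1]. For any $Z_{jl}\in L^q_{\rm loc}\mathcal C^{-\kappa}$ and $v_0\in\mathcal C^{s_0}$, equation (3.1) has a unique maximal solution in $C([0,T^*);\mathcal C^{s_0})\cap C((0,T^*);\mathcal C^{2\kappa})$. It depends continuously on $(v_0,Z)$. The local existence time depends only on the norms of the data. In particular $T^*<\infty$ forces $\|v(t)\|_\infty\to\infty$.

For $0<\lambda\le1$ define the submultiplicative norm

$$|g|_\lambda=\|g\|_\infty+\lambda^{2\kappa}[g]_{2\kappa},$$

where $[\cdot]_{2\kappa}$ is the Hölder seminorm. The standard semigroup bounds (see [RZ, Section 2]) give, for $0<t\le1$,

$$|S(t)g|_\lambda\le C|g|_\lambda,\qquad|S(t)g|_\lambda\le C\big(1+(\lambda^2/t)^\kappa\big)\min\big\{\|g\|_\infty,\ t^{-\kappa/2}\|g\|_{\mathcal C^{-\kappa}}\big\}.\tag{3.2}$$

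They also give $\|S(t)g-g\|_\infty\le Ct^\kappa|g|_1$.

Suppose that $\lambda^\alpha|v|_\lambda\le K$ and $\lambda^\alpha|\tilde v|_\lambda\le K$. The product estimate $\|Zg\|_{\mathcal C^{-\kappa}}\le C\|Z\|_{\mathcal C^{-\kappa}}\|g\|_{\mathcal C^{2\kappa}}$ gives

$$\|f(v)\|_\infty\le C_K\lambda^{-2-\alpha},\qquad\|R(t,v)\|_{\mathcal C^{-\kappa}}\le C_Kz(t)\lambda^{-2-2\kappa}.\tag{3.3}$$

The differences $f(v)-f(\tilde v)$ and $R(t,v)-R(t,\tilde v)$ obey the same bounds multiplied by $\lambda^\alpha|v-\tilde v|_\lambda$.

Write $\mathcal D_{t_0}g(t)=\int_{t_0}^tS(t-t')g(t')\,dt'$. Let $I=[t_0,t_0+s\lambda^2]$ have length at most $1$, and suppose $\lambda^\alpha|v|_\lambda\le K$ on $I$. By (3.2), (3.3) and Hölder's inequality, on $I$ we have

$$\lambda^\alpha|\mathcal D_{t_0}f(v)|_\lambda\le C_K(s+s^{3/4}),\qquad\lambda^\alpha|\mathcal D_{t_0}R(\cdot,v)|_\lambda\le C_K\lambda^{\alpha/2}\mathcal Z_I\,(s+s^{3/4}).\tag{3.4}$$

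Here we used $\lambda^{\alpha-3\kappa-2/q}\le\lambda^{\alpha/2}$. The same bounds hold for the Lipschitz constants. The contraction principle now gives the following lemma.

**Lemma 4.** *For each $K$ there is $s_K\in(0,\frac12]$ with the following property. Let $s\le s_K$ and $\mathcal Z_I\le K$, and let $g\in C(I;\mathcal C^{2\kappa})$ satisfy $\lambda^\alpha|g|_\lambda\le K$. Then*

$$v=g+\mathcal D_{t_0}[-bf(v)+R(\cdot,v)]$$

*has a solution on $I$ with $\lambda^\alpha|v-g|_\lambda\le C_Ks^{3/4}$. The map $g\mapsto v$ is $2$-Lipschitz for the norm $\sup_I|\cdot|_\lambda$.*

## 4. Blow-up on a surface

Assume (B), and let $U$ be given by Theorem 1. Linear maps in this section are real-linear. By (1.1), the potential $V_0=-b\,Df(U)$ satisfies

$$|\nabla^jV_0|\le C(|t|^{1/2}+|y|)^{-2-j},\qquad j=0,1.$$

We first invert the linearized operator on the plane. This requires no knowledge of its unstable eigenvalues.

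**Lemma 5.** *Write $\lambda=\sqrt{-t}$. There are $\beta\in(\alpha/2,\alpha)$, finite-dimensional spaces $F_t\subset C^2(\mathbb R^2)$, and a linear map $g\mapsto h=\mathcal Hg$ with the following property. Let $g:[-1,0)\to C_0(\mathbb R^2)$ be piecewise continuous, with $|g(t)|_\lambda\le\lambda^{-\beta-2}$. Then $(\partial_t-a\Delta-V_0)h=g$, and for $-\frac14\le t<0$,*

$$\|\nabla^jh(t)\|_\infty\le C\lambda^{-\beta-j},\qquad j=0,1,2.$$

*For such $t$, if $g$ vanishes on $[-1,t)$, then $h(t)\in F_t$.*

*Proof.* Let $\mathcal U(t,s)$ be the propagator of $\partial_t-a\Delta-V_0$ on $C_0(\mathbb R^2)$, and let $\tau_n=-4^{-n}$. By Gronwall's lemma, $\|\mathcal U(t,s)\|\le C$ for $\tau_n\le s\le t\le\tau_{n+1}$, uniformly in $n$.

We have $U(t/4,y/2)=2^\alpha e^{i\vartheta}U(t,y)$ for some real $\vartheta$. Hence the isometry $\mathcal Rh=e^{-i\vartheta}h(\cdot/2)$ satisfies

$$\mathcal R\,\mathcal U(t/4,s/4)=\mathcal U(t,s)\mathcal R.$$

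In terms of $h_n=\mathcal R^nh(\tau_n)$, the equation becomes

$$h_{n+1}=Bh_n+g_n,\qquad B=\mathcal R\,\mathcal U(-\tfrac14,-1),\qquad g_n=\mathcal R^{n+1}\int_{\tau_n}^{\tau_{n+1}}\mathcal U(\tau_{n+1},s)g(s)\,ds,$$

with $\|g_n\|_\infty\le C2^{n\beta}$.

Let $B_0=\mathcal Re^{\frac34a\Delta}$. Its powers $B_0^n=\mathcal R^ne^{(1-4^{-n})a\Delta}$ are uniformly bounded. By Duhamel's formula, $B-B_0$ maps the unit ball to uniformly Lipschitz functions bounded by $C(1+|y|)^{-2}$. So $B-B_0$ is compact. By the analytic Fredholm theorem, the spectrum of the complexification of $B$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Choose $\beta\in(\alpha/2,\alpha)$ so that the circle of radius $2^\beta$ misses the spectrum. Let $\Pi_s$ and $\Pi_u$ be the spectral projections for its interior and exterior. They preserve the real space, and $\Pi_u$ has finite rank. Then

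$$h_n=\sum_{0\le j<n}B^{n-1-j}\Pi_sg_j-\sum_{j\ge n}B^{n-1-j}\Pi_ug_j$$

solves the recursion, with $\|h_n\|_\infty\le C2^{n\beta}$ and $h_0\in\operatorname{ran}\Pi_u$. Let $h$ be the solution with $h(-1)=h_0$, and let $F_t=\mathcal U(t,-1)\operatorname{ran}\Pi_u$. This gives the bound for $j=0$ and the last assertion.

Duhamel's formula on $[2t,t]$ gives the bound for $j=1$ when $t\ge-\frac12$. Consequently $|V_0h+g|_\lambda\le C\lambda^{-\beta-2}$ there. A second application, using $\|\nabla^2e^{sa\Delta}\varphi\|_\infty\le Cs^{\kappa-1}[\varphi]_{2\kappa}$, gives the bound for $j=2$. The same smoothing shows that $F_t\subset C^2$. ∎

Use normal coordinates $y$ centred at $x_0$. In these coordinates,

$$|(\Delta_A-\Delta)g|\le C\big(|y||\nabla^2g|+|\nabla g|+|g|\big).\tag{4.1}$$

Let $0\le\chi\le1$ be a smooth cutoff at scale $r$, equal to $1$ for $|y|\le r$ and supported in $|y|\le2r$. The small radius $r$ is fixed in the proof below. Put

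$$\tilde U(t,y)=\chi(y)U(t-T,y),\qquad\lambda=\lambda(t)=\sqrt{T-t}.$$

**Proposition 6.** *For every $K$ and every sufficiently small $T>0$, there are a finite-dimensional space $F\subset\mathcal C^{2\kappa}$ and $\rho<\infty$ with the following property. Whenever $\mathcal Z_{[0,T]}\le K$, there is a continuous map*

$$\Theta:\{w_0\in\mathcal C^{2\kappa}:|w_0|_1\le1\}\to\{\phi\in F:|\phi|_1\le\rho\}$$

*such that the solution of (3.1) with $v(0)=\tilde U(0)+w_0+\Theta(w_0)$ exists on $[0,T)$ and satisfies*

$$|v(t)-\tilde U(t)|_\lambda\le\lambda^{-\beta}.\tag{4.2}$$

*Proof.* Let $\mathcal X\subset C([0,T);\mathcal C^{2\kappa})$ and $\mathcal Y\subset L^\infty_{\rm loc}([0,T)\times M)$ be the Banach spaces with norms

$$\|w\|_{\mathcal X}=\sup_t\lambda^\beta|w(t)|_\lambda,\qquad\|g\|_{\mathcal Y}=\|\lambda^{\beta+2}g\|_\infty.$$

Write $\mathcal D=\mathcal D_0$. Use (3.2) and substitute $t-t'=\lambda^2s$, so that $T-t'=\lambda^2(1+s)$. This gives

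$$\|\mathcal Dg\|_{\mathcal X}\le C\|g\|_{\mathcal Y}\int_0^\infty(1+s^{-\kappa})(1+s)^{-1-\beta/2}ds\le C\|g\|_{\mathcal Y}.$$

The function $(1+s^{-\kappa})s^{-\kappa/2}(1+s)^{-1-\kappa}$ lies in $L^{q'}(0,\infty)$. So the same substitution and Hölder's inequality show that

$$\|g(t)\|_{\mathcal C^{-\kappa}}\le z(t)\lambda^{-2-2\kappa}\quad\Longrightarrow\quad|\mathcal Dg(t)|_\lambda\le CK\lambda^{-3\kappa-2/q}\le CK\lambda^{-\alpha/2}.\tag{4.3}$$

*The linear problem.* Let $V=-b\,Df(\tilde U)=\chi^{2\sigma}V_0(t-T)$ and $\mathcal L=\partial_t-a\Delta_A-V$. Take $\sqrt T\le r\le\frac12$. Then $|V|_\lambda\le C\lambda^{-2}$, with $C$ independent of $r$ and $T$.

Given $g\in\mathcal Y$, regard $V\mathcal Dg$ as a function on the plane. Shift time by $T$, extend by zero to earlier times, and let $h=\mathcal H(V\mathcal Dg)$. With $\tilde\chi=\chi(\cdot/2)$, and shifting time back, set

$$\mathcal Pg=\mathcal Dg+\tilde\chi h.$$

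Then $\mathcal P:\mathcal Y\to\mathcal X$ is bounded uniformly in $T$, and $\mathcal Pg(0)\in F:=\tilde\chi F_{-T}$. Since $\tilde\chi V=V$,

$$\mathcal L\mathcal Pg=g+\mathcal Eg,\qquad\mathcal Eg=\tilde\chi(V_0-V)h+a\big(\tilde\chi\Delta h-\Delta_A(\tilde\chi h)\big).$$

By (4.1) and $|V_0-V|\le Cr^{-2}$, we have $|\mathcal Eg|\le Cr|\nabla^2h|+C_r(|\nabla h|+|h|)$. Lemma 5 gives

$$\|\mathcal E\|_{\mathcal Y\to\mathcal Y}\le Cr+C_r\sqrt T.$$

Fix $r$ small and then take $T$ small, so that this is at most $\frac12$. Then $\mathcal G=\mathcal P(1+\mathcal E)^{-1}:\mathcal Y\to\mathcal X$ is a right inverse of $\mathcal L$. It is bounded uniformly in $T$, and $\mathcal Gg(0)\in F$.

*The nonlinear problem.* Put

$$E=\partial_t\tilde U-a\Delta_A\tilde U+bf(\tilde U),\qquad\mathcal N(w)=-b\big[f(\tilde U+w)-f(\tilde U)-Df(\tilde U)w\big].$$

Then $v=\tilde U+w$ solves (3.1) if $\mathcal Lw=\mathcal N(w)-E+R(\cdot,\tilde U+w)$. It therefore suffices to solve

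$$w=e(w)+\mathcal G\big[Ve(w)+\mathcal N(w)-E\big],\qquad e(w)=S(t)w_0+\mathcal DR(\cdot,\tilde U+w).\tag{4.4}$$

On the unit ball of $\mathcal X$ we have $\lambda^\alpha|\tilde U+w|_\lambda\le C$, and the following bounds hold.

- By (1.1) and (4.1), $|E|\le C\lambda^{-1-\alpha}$. So $\|E\|_{\mathcal Y}\le CT^{(1+\beta-\alpha)/2}$.
- By Taylor's formula, $\mathcal N:\mathcal X\to\mathcal Y$ has size and Lipschitz constant at most $CT^{(\alpha-\beta)/2}$.
- By (3.3) and (4.3), $w\mapsto\mathcal DR(\cdot,\tilde U+w)\in\mathcal X$ has size and Lipschitz constant at most $CKT^{(\beta-\alpha/2)/2}$.
- We have $\|S(\cdot)w_0\|_{\mathcal X}\le CT^{\beta/2}|w_0|_1$ and $\|Ve\|_{\mathcal Y}\le C\|e\|_{\mathcal X}$.

All these powers of $T$ are positive. So for small $T$, the right side of (4.4) is a contraction of the unit ball. Its fixed point depends continuously on $w_0$. Finally, $\Theta(w_0):=w(0)-w_0$ lies in $F$ and has norm at most $\rho:=1+T^{-\beta/2-\kappa}$. ∎

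**Proof of Theorem 2(1) and (2).** Since $\beta<\alpha$, (4.2) gives $\lambda^\alpha|v(t,x_0)|\to Q(0)$. For (1), take $Z=0$. The solution is smooth for $t>0$, and we restart it at a positive time. For (2), take $K=\mathcal Z_{[0,1]}$, which is almost surely finite, and $u_0=\Psi(0)+v(0)$. ∎

## 5. Heavy tails: proof of Theorem 2(3)

The blow-up data of Proposition 6 have finite codimension. We reach them with a finite-dimensional family of shifts of the noise.

Let $v=u-\Psi$. We may assume $T^*>t_2$ almost surely, since otherwise $\mathbb P(X(u_0)=\infty)>0$. Let $C_S$ bound the norm of $S(t)$ on $(\mathcal C^{2\kappa},|\cdot|_1)$ for $t\le1$. By separability, there are deterministic $K$ and $v_*\in\mathcal C^{2\kappa}$ such that

$$\Omega_0=\big\{\mathcal Z_{[t_1,t_2]}\le K,\ |v(t_1)-v_*|_1\le1/(2C_S)\big\}$$

has positive probability. Take $T<(t_2-t_1)/2$, $F$ and $\rho$ from Proposition 6. Let $\mathbb B$ be the closed ball of radius $\rho+1$ in $F$. All constants below are deterministic.

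**Reaching the blow-up set.** For $\phi\in\mathbb B$ and $0<\tau<(t_2-t_1)/2$, put

$$h_\phi=\tau^{-1}\mathbf 1_{[t_1,t_1+\tau]}\,\big(\tilde U(0)+\phi-v_*\big).$$

Let $v^\phi$ solve (3.1) with the additional force $h_\phi$ and the same datum as $v$. On $\Omega_0$, apply Lemma 4 on $[t_1,t_1+\tau]$ with $\lambda=1$ and

$$g=S(t-t_1)v(t_1)+\mathcal D_{t_1}h_\phi.$$

This $g$ is bounded and Lipschitz in $\phi$, uniformly in $\tau$. By strong continuity of $S$ and compactness of $\mathbb B$,

$$|g(t_1+\tau)-\tilde U(0)-\phi|_1\le\tfrac12+o(1)\qquad(\tau\to0),$$

uniformly on $\Omega_0\times\mathbb B$. So we can fix a deterministic $\tau$ such that, on $\Omega_0$, the map

$$w_0(\phi):=v^\phi(t_1+\tau)-\tilde U(0)-\phi$$

is uniformly Lipschitz on $\mathbb B$ and satisfies $|w_0(\phi)|_1\le1$.

Apply Proposition 6 from the initial time $t_1+\tau$. By Brouwer's theorem, $\Theta\circ w_0$ has a fixed point $\phi_*$, depending on the noise, with $|\phi_*|_1\le\rho$. Then $v^{\phi_*}$ satisfies the time translate of (4.2), and blows up at $T_1=t_1+\tau+T<t_2$.

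**Nearby solutions become large.** Let $\lambda_j^2=(1-s)^jT$ and $\tau_j=T_1-\lambda_j^2$, so that $\tau_{j+1}=\tau_j+s\lambda_j^2$. By (4.2), $\lambda_j^\alpha|v^{\phi_*}(\tau_j)|_{\lambda_j}\le C$. Thus, for a fixed small $s$, Lemma 4 applies on every $[\tau_j,\tau_{j+1}]$ to all data within $|\cdot|_{\lambda_j}$-distance $1$ of $v^{\phi_*}(\tau_j)$. Each step multiplies distances by at most a constant.

By induction, there is $C_1>1$ such that, if $|\phi-\phi_*|_1\le C_1^{-j-1}$, then $v^\phi$ exists up to $\tau_j$ and

$$\|v^\phi(\tau_j)\|_\infty\ge Q(0)\lambda_j^{-\alpha}-\lambda_j^{-\beta}-1.$$

Define $X^\phi$ as $X(u_0)$, with $v^\phi$ in place of $v$. By (F2), it is jointly measurable in $\phi$ and the noise. The last estimate shows that, for some $\nu_1$ and all large $\Lambda$, the set $\{\phi\in\mathbb B:X^\phi\ge\Lambda\}$ has normalized volume at least $\Lambda^{-\nu_1}$ on $\Omega_0$. By Fubini's theorem, for each large $\Lambda$ there is a deterministic $\phi\in\mathbb B$ with

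$$\mathbb P(X^\phi\ge\Lambda)\ge\mathbb P(\Omega_0)\Lambda^{-\nu_1}.$$

**Removing the force.** Adding $h_\phi$ to $\sqrt{2\gamma}\,\xi$ changes $\Psi$ to $\Psi+\mathcal D_0h_\phi$. By the binomial formula for Wick powers, it changes $v$ to $v^\phi-\mathcal D_0h_\phi$. The function $\mathcal D_0h_\phi$ is bounded on $[0,t_2]\times M$, uniformly in $\phi\in\mathbb B$.

The shifts $h_\phi$ are bounded in $L^2(\mathbb R\times M)$, so their Cameron–Martin densities are bounded in $L^2(\mathbb P)$. By Cauchy–Schwarz,

$$\mathbb P(X^\phi\ge\Lambda)\le C\,\mathbb P\big(X(u_0)\ge\Lambda-C\big)^{1/2}.$$

The claim follows with $\nu=2\nu_1+1$. ∎

## 6. Proof of Theorem 3

**Lemma 7 (Liouville theorem).** *Assume (G). Every bounded solution of $\partial_tu=a\Delta u-bf(u)$ on $(-\infty,0)\times\mathbb R^2$ vanishes.*

*Proof.* By interior parabolic regularity, $u$ is smooth with bounded derivatives. Normalize $a=e^{i\theta}$ and $\bar b=e^{i\varphi}$, and write $a_1=\cos\theta$, $b_1=\cos\varphi$. For $L\ge1$ let

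$$\chi=\exp\big(-\sqrt{1+|y|^2/L^2}\big),$$

so that $|\nabla\chi|\le\chi/L$ and $\int\chi=CL^2$. Direct differentiation gives, for $p>2$ and $\zeta\in\mathbb C$,

$$\operatorname{Re}\big[\zeta\,\nabla u\cdot\nabla(|u|^{p-2}\bar u)\big]\ge\Big(\frac p2\operatorname{Re}\zeta-\frac{p-2}2|\zeta|\Big)|u|^{p-2}|\nabla u|^2.\tag{6.1}$$

*Case 1: $\sigma(1-a_1)<1$.* Choose $p>2\sigma$ with $p(1-a_1)<2$, and let $I=\int\chi|u|^p$. The coefficient in (6.1) is positive for $\zeta=a$. Integration by parts and Young's inequality give

$$I'+L^{-2}I\le\int\chi\big(CL^{-2}|u|^p-pb_1|u|^{p+2\sigma}\big)\le CL^{-p/\sigma}.$$

Since $I$ is bounded on $(-\infty,0)$, we get $I\le CL^{2-p/\sigma}$. Letting $L\to\infty$ gives $u=0$.

*Case 2: $c<\sin\psi$, where $\psi=\arccos\frac\sigma{\sigma+1}$.* This is the second condition in (G). Conjugating if necessary, assume $\theta+\varphi\ge0$. Since $c=-\cos(\theta+\varphi)$, we have $\theta+\varphi<\frac\pi2+\psi$.

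Let $\Sigma$ be the closed sector $|\arg\zeta|\le\psi$. We claim that, for some $\delta>0$,

$$\operatorname{dist}(\delta a+\bar b,\Sigma)<2\sqrt{\delta a_1b_1}.\tag{6.2}$$

If $\min(\theta,\varphi)<\psi$, choose $\delta$ so that $\arg(\delta a+\bar b)=\min(\psi,\frac{\theta+\varphi}2)$. The distance is then zero. Otherwise the distance is $\delta\sin(\theta-\psi)+\sin(\varphi-\psi)$. Optimizing in $\delta$ gives (6.2), because

$$a_1b_1-\sin(\theta-\psi)\sin(\varphi-\psi)=\cos\psi\,\cos(\theta+\varphi-\psi)>0.$$

Write $g=-\Delta u$ and $f=f(u)$, and let

$$E=\int\chi\Big(\frac12|\nabla u|^2+\frac\delta{2\sigma+2}|u|^{2\sigma+2}\Big).$$

Since $\partial_tu=-(ag+bf)$,

$$E'=-\int\chi\Big(a_1|g|^2+\delta b_1|f|^2+\operatorname{Re}\big[(\delta a+\bar b)g\bar f\big]\Big)-\operatorname{Re}\int\nabla\chi\cdot\nabla u\,\partial_t\bar u.$$

Split $\delta a+\bar b=\zeta+\zeta'$ with $\zeta\in\Sigma$ and $|\zeta'|<2\sqrt{\delta a_1b_1}$. The $\zeta'$ term is strictly absorbed by the two squares. Integrate the $\zeta$ term by parts and use (6.1) with $p=2\sigma+2$, whose coefficient is nonnegative on $\Sigma$. For some $\varepsilon_0>0$ we obtain

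$$E'\le-\varepsilon_0\int\chi(|g|^2+|f|^2)+CL^{-2}\int\chi|\nabla u|^2.$$

Another integration by parts gives $\int\chi|\nabla u|^2\le2\int\chi|u||g|+L^{-2}\int\chi|u|^2$. By Young's inequality,

$$E'+L^{-2}E\le\int\chi\big(CL^{-4}|u|^2+CL^{-2}|u|^{2\sigma+2}-\varepsilon_0|u|^{4\sigma+2}\big)\le CL^{-2-2/\sigma}.$$

As before, $E\le CL^{-2/\sigma}$. Letting $L\to\infty$ gives $u=0$. ∎

**Proposition 8.** *Assume (G). There is $C$, depending only on $M,A,a,b,\sigma,\kappa,q$, such that every solution $v\in C((0,t];\mathcal C^{2\kappa})$ of (3.1) with $t\le1$ satisfies*

$$\|v(t)\|_\infty\le C\big(t^{-1/(2\sigma)}+\mathcal Z_{[0,t]}^2\big).$$

*Proof.* Let

$$H(t)=\max\big(\|v(t)\|_\infty^{2/\alpha},\ [v(t)]_{2\kappa}^{2/(\alpha+2\kappa)}\big).$$

We prove that $H(t)\le C(t^{-1}+\mathcal Z_{[0,t]}^{4\sigma})$. Suppose not. Then there are solutions $v_n$ on $(0,T_n]$, $T_n\le1$, with coefficients of norm $\mathcal Z_n$ on $[0,T_n]$, such that

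$$r_nH_n(T_n)\ge n,\qquad r_n=\tfrac12\big(T_n^{-1}+\mathcal Z_n^{4\sigma}\big)^{-1}.$$

Let $s_n$ maximize $(t-T_n+r_n)H_n(t)$ on $[T_n-r_n,T_n]$, and put $\lambda_n=H_n(s_n)^{-1/2}$. Then $n\lambda_n^2\le s_n-T_n+r_n\le r_n$. Hence

$$\lambda_n\to0,\qquad\lambda_n^{\alpha/2}\mathcal Z_n\to0.$$

By maximality, $H_n\le2\lambda_n^{-2}$ on $I_n=[s_n-n\lambda_n^2/2,\,s_n]$. Therefore

$$\lambda_n^\alpha|v_n|_{\lambda_n}\le4\ \text{ on }I_n,\qquad\lambda_n^\alpha|v_n(s_n)|_{\lambda_n}\ge1.$$

For $0<s\le1$ and large $n$, Duhamel's formula with (3.2) and (3.4) gives

$$1\le Cs^{-\kappa}\lambda_n^\alpha\|v_n(s_n-s\lambda_n^2)\|_\infty+Cs^{3/4}.$$

Fix $s$ small. There are then points $x_n\in M$ for which $\lambda_n^\alpha|v_n(s_n-s\lambda_n^2,x_n)|$ is bounded away from zero. Using an orthonormal frame at $x_n$, set

$$u_n(t,y)=\lambda_n^\alpha\,v_n\big(s_n+\lambda_n^2t,\ \exp_{x_n}(\lambda_ny)\big).$$

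These functions are uniformly bounded and uniformly Hölder in space. They are uniformly Hölder in time by (3.4) and the bound on $S(t)g-g$. A subsequence converges locally uniformly on $(-\infty,0]\times\mathbb R^2$ to a bounded function $u$ with $u(-s,0)\ne0$.

Fix $L>0$ and let $e_n=\mathcal D_{s_n-L\lambda_n^2}R_n(\cdot,v_n)$ on $[s_n-L\lambda_n^2,s_n]$. By (3.4), $\lambda_n^\alpha e_n\to0$ uniformly. Also

$$(\partial_t-a\Delta_A)(v_n-e_n)=-bf(v_n).$$

In the rescaled coordinates, the coefficients of $\lambda_n^2\Delta_A$ converge smoothly on compact sets to those of $\Delta$. Passing to the limit in distributions, and using that $L$ is arbitrary, we find that $u$ is a nonzero bounded ancient solution. This contradicts Lemma 7. ∎

Applying Proposition 8 on translated intervals gives, for every datum and all $0<t<T^*$,

$$\|v(t)\|_\infty\le C\Big(\min(t,1)^{-1/(2\sigma)}+\mathcal Z_{[(t-1)_+,\,t]}^2\Big).$$

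By (F2), $T^*=\infty$ for all data whenever $z\in L^q_{\rm loc}$. This covers (CGL). By (F1), it also covers (SCGL) on a single event of probability one. Finally,

$$\sup_{u_0}X(u_0)\le C\big(1+t_1^{-1/(2\sigma)}+\mathcal Z_{[0,t_2]}^2\big),$$

and (F1) gives the tail bound. This proves Theorem 3. ∎
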